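\documentclass{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\on}{on}
\DeclareMathOperator{\pad}{pad}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}
\title{Majority Has No Linear-Size Monotone Circuits:\\
A Tradeoff among Input Length, Size, and Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The majority of $n$ bits can be computed with $O(n)$ gates if negations are allowed, and with $O(n\log n)$ gates if they are not. We prove that without negations a linear number of gates is not enough.

Quantitatively, let $2\Delta\le k\le(n+1)/2$. Suppose a circuit of binary AND and OR gates, of any depth and fan-out, accepts all inputs with at least $k$ ones and rejects all inputs with at most $k-\Delta$ ones. Then it has $\Omega(n\log\log(k/\Delta))-O(n)$ gates (Theorem~\ref{thm:main}). In particular, majority needs
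\[\Omega(n\log\log n)\]
gates (Corollary~\ref{cor:majority}). The earlier lower bounds known to us are linear, with leading terms $3.5n$ and $4n$.

The proof resembles the recyclable recruit-train-retain template that Wang and Duursma developed for polar codes. As an application, a linear-size circuit for majority must contain $\log\log n-O(1)$ negations (Theorem~\ref{thm:neg}).
\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{ circuit} that counts is judged by three numbers: how many inputs $n$ it reads, how many gates $s$ it spends, and how small a difference $\Delta$ in the count it can notice. One would like a fine resolution at a bounded price per input. With negations this is possible, since a tree of adders counts exactly with $O(n)$ gates \cite{MP75}.

Let $T^n_k$ be the function that equals $1$ when at least $k$ of its $n$ inputs are ones. \emph{Majority} is $T^n_{\lceil n/2\rceil}$. These functions are monotone, so AND and OR gates suffice to compute them. The sorting network of Ajtai, Koml\'os, and Szemer\'edi \cite{AKS83} shows that the least number $s(n)$ of such gates for majority satisfies
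\begin{equation}
s(n)/n=O(\log n).
\end{equation}
Whether this ratio is bounded is an old question of circuit complexity; see \cite[Chapter~6]{Wegener87} and \cite{HMP06} for the background. We show that it tends to infinity. All logarithms are binary.

\subsection{Polarization in Gate Notation}

On the erasure channel, Ar\i kan's transformation \cite{Arikan09} acts on two erasure indicators by
\begin{equation}
(x,y)\longmapsto(x\vee y,\;x\wedge y).
\end{equation}
Every synthetic channel is therefore a monotone formula. Its partial distance is the least number of ones that turn it on. The OR keeps this number and the AND doubles it.

The same pair of gates is a comparator, and it preserves the number of ones. Suppose we want to \emph{hide} the input $x$, so that raising it goes unnoticed. Setting $y=1$ blinds the OR, but the AND still responds. If that AND meets another AND in the next comparator, blinding the next OR takes two more ones. The one after that takes four. Each doubling of our budget costs the circuit one more gate per input.

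Alekseev \cite{Alekseev69} used this doubling to prove that a comparator network selecting the $k$ largest of $n$ numbers has at least $(n-k)\lceil\log(k+1)\rceil$ comparators; see also \cite[Section~5.3.4]{Knuth98}.

\subsection{What Fan-Out Changes}

A general circuit may reuse a value, and it needs to produce only one bit. Two obstacles appear.

First, many inputs may share a gate, and every cheap way of turning that gate on may use the very input we want to hide. We handle this by ordering the inputs at random and blinding gates with earlier inputs only.

Second, a gate may stay off until the count is almost $k$ and then open new paths for all inputs at once. The identity
\begin{equation}\label{eq:pseudo}
T^n_k(x)=\bigvee_{i}x_i\wedge T^{n-1}_{k-1}(x\text{ without }x_i)
\end{equation}
shows how late this can happen. We handle this by hiding many inputs simultaneously, so that we can stop well short of $k$, and by trying again whenever the attempt fails.

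\subsection{The Three Regimes}

\subsubsection{Fixed Threshold}
Here $k$ is constant and $n\to\infty$. About $2n$ gates are necessary and sufficient for $k=2$ \cite[Chapter~6]{Wegener87}. In general $O(n\log k)$ gates suffice: sort blocks of size $k$ by \cite{AKS83}, and merge them one at a time, keeping the top $k$. The known lower bounds on $s/n$ do not tend to infinity with $k$.

\subsubsection{Growing Threshold}
For majority, Dunne \cite{Dunne84} proved a lower bound with leading term $3.5n$. An unpublished manuscript of Long is reported to reach $4n$; see \cite{HMP06}. We know of no earlier superlinear bound. The $\Omega(n\log n)$ bounds for sorting and merging \cite{LS74,PV76} rely on having many outputs. Razborov's method \cite{Razborov85} gives far larger bounds, but for functions such as clique.

\subsubsection{Approximate Threshold}
Here the circuit may answer arbitrarily when the count lies strictly between $k-\Delta$ and $k$. For $k=n/2$ and a fixed ratio $k/\Delta$, the constant-depth approximate sorters of \cite{AKS83} lead to circuits of linear size. Our theorem says that the constant must grow with $k/\Delta$. The other two regimes are the case $\Delta=1$.

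\section{Preliminary}

This section fixes notation and proves two small lemmas.

\subsection{Circuits and Separators}

A \emph{monotone circuit} is a directed acyclic graph. Its sources are the inputs, identified with $[n]=\{1,\dots,n\}$. Every other node is a \emph{gate}, which computes the AND or the OR of its one or two predecessors. One node is the output. The \emph{size} is the number of gates.

We identify an assignment with the set $A\subseteq[n]$ of inputs equal to $1$. Write $\on(A)$ for the set of nodes with value $1$. Monotonicity says that
\begin{equation}
A\subseteq A'\quad\text{implies}\quad\on(A)\subseteq\on(A').
\end{equation}

For integers $1\le\Delta\le k\le n$, a circuit is a \emph{$(k,\Delta)$-separator} if it outputs $1$ whenever $|A|\ge k$ and outputs $0$ whenever $|A|\le k-\Delta$. Thus a $(k,1)$-separator computes $T^n_k$.

Fixing $j\le k-\Delta$ inputs to $1$ leaves a $(k-j,\Delta)$-separator on $n-j$ inputs. The constants can be eliminated without increasing the size.

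\subsection{Neighborhoods}\label{sec:nbhd}

A node with $f>2$ outgoing wires can be given a binary tree of $f-2$ gates that copy its value. A circuit of size $s$ has at most $2s$ wires. Hence it is equivalent to a circuit with
\begin{equation}\label{eq:nodes}
S\le n+3s
\end{equation}
nodes in which all in-degrees and out-degrees are at most $2$. We call such a circuit \emph{binary}, and we assume a binary circuit for the rest of this section.

Fix an integer $\ell\ge1$ and put $b=2^{\ell+1}$. The \emph{neighborhood} $F(i)$ of an input $i$ is the set of nodes reachable from $i$ by a directed path with at most $\ell$ edges. The degree bounds give two facts:
\begin{itemize}
\item $|F(i)|\le b-1$ for every input $i$;
\item every node lies in $F(i)$ for at most $b/2$ inputs $i$.
\end{itemize}

\subsection{Traces and Silent Inputs}

For $i\notin A$, the \emph{trace} of $i$ at $A$ is
\begin{equation}
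K(A,i)=\on(A\cup\{i\})\setminus\on(A).
\end{equation}
Call $i$ \emph{silent at $A$} if $|K(A,i)\cap F(i)|\le\ell$.

\begin{lem}\label{lem:super}
Let $I$ be a nonempty set of inputs outside $A$. Suppose they are all silent at $A$ and have pairwise disjoint neighborhoods. Then
\begin{equation}\label{eq:super}
\on(A\cup I)=\bigcup_{i\in I}\on(A\cup\{i\}).
\end{equation}
\end{lem}

\begin{IEEEproof}
A gate changes its value only if a predecessor does. So every node of $K(A,i)$ is the end of a directed path that starts at $i$ and stays in $K(A,i)$. If such a path had $\ell$ or more edges, its first $\ell+1$ nodes would lie in $K(A,i)\cap F(i)$, contrary to silence. Hence every successor of a node of $K(A,i)$ lies in $F(i)$.

The inclusion $\supseteq$ in (\ref{eq:super}) is monotonicity. We prove $\subseteq$ node by node in topological order. It is clear for inputs. Let $g$ be a gate. By induction, the predecessors of $g$ whose values differ between $A$ and $A\cup I$ are exactly those in $\bigcup_{i\in I}K(A,i)$.

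If a predecessor lies in $K(A,i)$, then $g\in F(i)$. By disjointness this happens for at most one $i\in I$. If it happens for $i$, the predecessors of $g$ have the same values under $A\cup I$ as under $A\cup\{i\}$. If it happens for no $i$, they have the same values as under $A$. In both cases, $g\in\on(A\cup I)$ puts $g$ in the right-hand side.
\end{IEEEproof}

\subsection{Random Supply and the Potential}

Let $X,L\subseteq[n]$ and let $w\ge1$ be an integer. We think of $X$ as the ones already planted, $L$ as a supply of further inputs, and $w$ as a budget. Define the set of \emph{affordable} nodes
\begin{equation}
Z(X,L,w)=\bigcup_{Y\subseteq L,\ |Y|\le w}\on(X\cup Y).
\end{equation}
It grows with each of its three arguments. A set $Y$ in this union with $g\in\on(X\cup Y)$ is a \emph{witness} for $g$.

A \emph{random recruit} is a pair $(L,i)$ drawn as follows. Take a uniform permutation $\sigma$ of $[n]$ and an independent uniform $t\in\{1,\dots,\lceil n/2\rceil\}$. Put
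\begin{equation}
L=\{\sigma(1),\dots,\sigma(t-1)\},\qquad i=\sigma(t).
\end{equation}
Then $i$ is uniform on $[n]$. Given $L$, it is uniform on $[n]\setminus L$, a set with more than $n/2$ elements. Define the \emph{potential}
\begin{equation}
\Phi(X,w)=\E\,|Z(X,L,w)|,\qquad 0\le\Phi\le S.
\end{equation}

\begin{lem}\label{lem:supply}
Fix $X\subseteq X'$ and $w\le w'$. For a random recruit $(L,i)$,
\begin{equation}\label{eq:tele}
\E\,\bigl|Z(X',L\cup\{i\},w')\setminus Z(X',L,w')\bigr|\le\frac{2S}{n},
\end{equation}
and
\begin{multline}\label{eq:hit}
\Prob\bigl\{F(i)\text{ meets }Z(X',L,w')\setminus Z(X,L,w)\bigr\}\\
\le\frac bn\bigl(\Phi(X',w')-\Phi(X,w)\bigr).
\end{multline}
\end{lem}

\begin{IEEEproof}
Fix $\sigma$. As $t$ varies, the sets in (\ref{eq:tele}) are the successive differences of an increasing chain of sets of nodes. Their sizes sum to at most $S$. Averaging over the $\lceil n/2\rceil$ values of $t$ gives (\ref{eq:tele}).

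For (\ref{eq:hit}), condition on $L$. This determines the set $D=Z(X',L,w')\setminus Z(X,L,w)$. At most $|D|b/2$ inputs have a neighborhood meeting $D$, and $i$ is uniform on more than $n/2$ inputs. So the conditional probability is at most $|D|b/n$. The two sets defining $D$ are nested, so $\E|D|=\Phi(X',w')-\Phi(X,w)$.
\end{IEEEproof}

The telescoping in (\ref{eq:tele}) is the standard count of pivotal players along a random order \cite{SS54}.

\section{The Recruit-Train-Retain Template}

\subsection{A Brief History}

The template comes from polar coding. One \emph{recruits} synthetic channels that are already fairly reliable, \emph{trains} them by further transformations, and \emph{retains} those for which the training worked. Ar\i kan and Telatar \cite{AT09} do this once. Mondelli, Hassani, and Urbanke \cite{MHU16} choose the moment of recruiting so as to trade rate against error probability.

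Wang and Duursma \cite{WD18} named the template and made it \emph{recyclable}. They run many short rounds, each at its own scale. A round loses recruits in a few explicitly bounded ways, and what is lost is passed on to the next round. This lets them control two competing quantities at once, the gap to capacity and the reliability.

Our proof resembles this scheme, though it uses none of their theorems. The role of the gap to capacity is played by the distance $r$ from the planted set to the threshold. The role of the partial distance is played by the budget $w$.

\subsection{Recycling Failed Rounds}

We name our steps after the template and take the side of the adversary, who wants the circuit to miscount. A round starts from a planted set $X$ and aims at size $k-r$.
\begin{itemize}
\item \emph{Recruit.} Draw $2r$ inputs, each with its own supply.
\item \emph{Train.} For each recruit, plant ones that turn on every affordable node in its neighborhood. Do not plant the recruit itself.
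\item \emph{Retain.} Keep the recruits that are now silent and do not interfere with one another.
\end{itemize}
If $r$ recruits are retained, we raise them all. The count reaches $k$, and by Lemma~\ref{lem:super} the output stays $0$.

A correct circuit must therefore spoil the round. We will see that it can do so only if planting and a larger budget make many new nodes affordable. We then \emph{recycle}: the planted ones stay, $r$ shrinks, $w$ grows, and a new round begins. The potential never decreases, so a small circuit can spoil only a few rounds.

\section{Main Results: To Trade Size for Resolution}

The lemma describes one round. The theorem follows by repeating it.

\begin{lem}\label{lem:round}
Consider a binary monotone $(k,\Delta)$-separator on $n$ inputs with $k\le n/8$ and $S\le\ell n/16$ nodes. Put $b=2^{\ell+1}$. Let $w\ge b$ and $r>\Delta$ be integers, and let $X\subseteq[n]$ satisfy
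\begin{equation}
|X|=k-3bwr.
\end{equation}
Then there is a set $X'\supseteq X$ such that $|X'|=k-r$ and
\begin{equation}
\Phi(X',bw)\ge\Phi(X,w)+\frac n{8b}.
\end{equation}
\end{lem}

\begin{IEEEproof}
See Section~\ref{pf:round}. Sections \ref{sec:fill} and~\ref{sec:silent} carry the idea, and the subsections between them are three short estimates.
\end{IEEEproof}

\begin{thm}\label{thm:main}
Let $2\Delta\le k\le(n+1)/2$. Every monotone $(k,\Delta)$-separator on $n$ inputs has size
\begin{equation}\label{eq:main}
s\ge\frac n{288}\Bigl(\log\log\frac k\Delta-52\Bigr).
\end{equation}
\end{thm}

\begin{IEEEproof}
See Section~\ref{pf:main}.
\end{IEEEproof}

\begin{cor}\label{cor:majority}
Every monotone circuit for the majority of $n$ bits has size $\Omega(n\log\log n)$.
\end{cor}

\begin{IEEEproof}
Take $k=\lceil n/2\rceil$ and $\Delta=1$.
\end{IEEEproof}

The constants are not optimized, and the bound is of asymptotic interest only.

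\section{Prove Lemma~\ref{lem:round}}\label{pf:round}

Suppose the conclusion is false. That is, every $X'\supseteq X$ with $|X'|=k-r$ satisfies
\begin{equation}\label{eq:contrary}
\Phi(X',bw)-\Phi(X,w)<\frac n{8b}.
\end{equation}
We will find a set of at least $k$ inputs that the circuit rejects.

\subsection{First fix the number of recruits and the padding}

Put $m=2r$. Since $3bwr\le k\le n/8$ and $w\ge b$,
\begin{equation}\label{eq:m}
m\le\frac n{12b^2}.
\end{equation}

For a set $U$ with $|U|\le k-r$, define
\[\pad(U)=U\cup\{1,\dots,p\},\]
where $p\ge0$ is the least integer for which this union has exactly $k-r$ elements. Enlarging $U$ cannot increase $p$. Hence, whenever $|U\cup Y|\le k-r$,
\begin{equation}\label{eq:pad}
\pad(U\cup Y)\subseteq\pad(U)\cup Y.
\end{equation}

\subsection{Second recruit, train, and retain}\label{sec:fill}

\emph{Recruit.} Draw independent random recruits $(L_a,i_a)$ for $a=1,\dots,m$.

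\emph{Train.} For each node of $F(i_a)\cap Z(X,L_a,w)$, take its lexicographically first witness. Let $Y_a$ be the union of these witnesses. Then $Y_a$ is a function of $(L_a,i_a)$ alone, and
\begin{gather}
Y_a\subseteq L_a,\qquad |Y_a|\le(b-1)w\le bw-1,\label{eq:Ysize}\\
F(i_a)\cap Z(X,L_a,w)\subseteq\on(X\cup Y_a).\label{eq:blind}
\end{gather}
The union of $X$ and all the $Y_a$ has at most $k-3bwr+2bwr\le k-r$ elements. So we may define
\begin{equation}
A=\pad\Bigl(X\cup\bigcup_{c}Y_c\Bigr),\quad
X_a=\pad\Bigl(X\cup\bigcup_{c\ne a}Y_c\Bigr).
\end{equation}
The set $A$ is what we plant. The set $X_a$ is what would be planted without recruit $a$. It contains $X$, has $k-r$ elements, and is \emph{independent} of $(L_a,i_a)$. By (\ref{eq:pad}),
\begin{equation}\label{eq:sandwich}
X\cup Y_a\subseteq A\subseteq X_a\cup Y_a.
\end{equation}

\emph{Retain.} Define
\begin{align}
P_a&=Z(X_a,L_a\cup\{i_a\},bw)\setminus Z(X_a,L_a,bw),\\
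D_a&=Z(X_a,L_a,bw)\setminus Z(X,L_a,w).
\end{align}
Call recruit $a$
\begin{itemize}
\item \emph{crowded} if $i_a\in X_a$, or if $F(i_a)$ meets $F(i_c)$ for some $c\ne a$;
\item \emph{deep} if $|P_a|>\ell$;
\item \emph{exposed} if $F(i_a)$ meets $D_a$.
\end{itemize}
Retain the recruits that are none of these.

\subsection{Third estimate the crowded recruits}

Condition on all recruits other than $a$. The input $i_a$ is still uniform on $[n]$, so it lies in $X_a$ with probability at most $k/n\le1/8$.

The other neighborhoods contain fewer than $mb$ nodes in total, and each node lies in at most $b/2$ neighborhoods. So $F(i_a)$ meets one of them with probability at most $mb^2/(2n)$. This is at most $1/24$ by (\ref{eq:m}). Therefore
\begin{equation}\label{eq:crowded}
\Prob\{a\text{ is crowded}\}\le1/4.
\end{equation}

\subsection{Fourth estimate the deep recruits}

Condition on $X_a$. By independence, $(L_a,i_a)$ is still a random recruit. Formula (\ref{eq:tele}) with $X'=X_a$ and $w'=bw$ gives $\E|P_a|\le2S/n\le\ell/8$. By Markov's inequality,
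\begin{equation}\label{eq:deep}
\Prob\{a\text{ is deep}\}\le1/8.
\end{equation}

\subsection{Fifth estimate the exposed recruits}

Condition on $X_a$ again. Assumption (\ref{eq:contrary}) applies to $X'=X_a$. Together with (\ref{eq:hit}) it gives
\begin{equation}\label{eq:exposed}
\Prob\{a\text{ is exposed}\}\le\frac bn\cdot\frac n{8b}=\frac18.
\end{equation}

\subsection{Sixth show that retained recruits are silent}\label{sec:silent}

Let $a$ be retained. We have $i_a\notin X_a$ because $a$ is not crowded, and $i_a\notin Y_a$ because $Y_a\subseteq L_a$. By (\ref{eq:sandwich}), $i_a\notin A$.

Take any node $g\in K(A,i_a)\cap F(i_a)$. We show that $g\in P_a$.

The node $g$ is on under $A\cup\{i_a\}$. By (\ref{eq:sandwich}) it is on under $X_a\cup Y_a\cup\{i_a\}$. By (\ref{eq:Ysize}), the set $Y_a\cup\{i_a\}$ lies in $L_a\cup\{i_a\}$ and has at most $bw$ elements. Hence
\begin{equation}
g\in Z(X_a,L_a\cup\{i_a\},bw).
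\end{equation}

Suppose that also $g\in Z(X_a,L_a,bw)$. Since $a$ is not exposed, $g\notin D_a$, and so $g\in Z(X,L_a,w)$. By (\ref{eq:blind}) and (\ref{eq:sandwich}),
\[g\in\on(X\cup Y_a)\subseteq\on(A).\]
This contradicts $g\in K(A,i_a)$. Hence $g\in P_a$.

Since $a$ is not deep, $|K(A,i_a)\cap F(i_a)|\le|P_a|\le\ell$. That is, $i_a$ is silent at $A$.

\subsection{Seventh exhibit the miscounted input}

By (\ref{eq:crowded}), (\ref{eq:deep}), and (\ref{eq:exposed}), each recruit is retained with probability at least $1/2$. So some outcome retains at least $m/2=r$ recruits. Fix such an outcome, and let $I$ be the set of retained inputs.

These inputs lie outside $A$ and are silent at $A$. Their neighborhoods are pairwise disjoint, so in particular the inputs are distinct. Thus
\begin{equation}
|A\cup I|\ge(k-r)+r=k.
\end{equation}
For each $i\in I$, the set $A\cup\{i\}$ has $k-r+1\le k-\Delta$ elements, so the circuit rejects it. By Lemma~\ref{lem:super}, the circuit rejects $A\cup I$ as well. A $(k,\Delta)$-separator cannot do this, and Lemma~\ref{lem:round} is proved.

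\section{Prove Theorem~\ref{thm:main} by Repeating Lemma~\ref{lem:round}}\label{pf:main}

\subsection{First choose some constants}

Assume for now that $2\Delta\le k\le n/8$. Make the circuit binary as in Section~\ref{sec:nbhd}, and put
\begin{equation}
\ell=\Bigl\lceil\frac{16(n+3s)}n\Bigr\rceil,\qquad b=2^{\ell+1},\qquad J=\ell b.
\end{equation}
Then $16\le\ell\le17+48s/n$, and $S\le\ell n/16$ by (\ref{eq:nodes}).

Define budgets forward and distances backward:
\begin{equation}
w_j=b^{j+1},\qquad r_J=2\Delta,\qquad r_j=3w_{j+1}r_{j+1}.
\end{equation}
Since $2\cdot3^J\le b^J$ and $J\ge5$,
\begin{equation}\label{eq:r0}
r_0=2\Delta\cdot3^J\,b^{J(J+3)/2}\le\Delta\,b^{J^2}.
\end{equation}

\subsection{Second recycle $J$ times}

Suppose $r_0\le k$, and choose any $X_0$ with $|X_0|=k-r_0$. For $j=0,\dots,J-1$, apply Lemma~\ref{lem:round} with $X=X_j$, $w=w_j$, and $r=r_{j+1}$. Its hypotheses hold because $w_j\ge b$, $r_{j+1}>\Delta$, and $r_j=3bw_jr_{j+1}$.

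The lemma returns a set $X_{j+1}$ with $|X_{j+1}|=k-r_{j+1}$ and
\begin{equation}
\Phi(X_{j+1},w_{j+1})\ge\Phi(X_j,w_j)+\frac n{8b}.
\end{equation}
After $J$ rounds the potential is at least $Jn/(8b)=\ell n/8$, which exceeds $S$. This is impossible. Therefore $k<r_0$.

\subsection{Third solve for the size}

By (\ref{eq:r0}),
\begin{equation}
\log\frac k\Delta<J^2\log b=4(\ell+1)\ell^2\cdot4^\ell\le8^\ell.
\end{equation}
The last step uses $4(\ell+1)\ell^2\le2^\ell$, which holds for $\ell\ge16$. Hence $\log\log(k/\Delta)<3\ell\le51+144s/n$, that is,
\begin{equation}\label{eq:small}
s>\frac n{144}\Bigl(\log\log\frac k\Delta-51\Bigr).
\end{equation}

\subsection{Fourth allow thresholds up to $(n+1)/2$}

We may assume that the right-hand side of (\ref{eq:main}) is positive. In particular $k/\Delta\ge256$ and $n\ge31$. Put
\[k'=\min(k,\lfloor n/16\rfloor),\qquad n'=n-(k-k').\]
Then $k'\ge k/16\ge2\Delta$ and $n'\ge n/2\ge8k'$.

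Fixing $k-k'$ inputs to $1$ leaves a $(k',\Delta)$-separator on $n'$ inputs, of size at most $s$. Since $k'/\Delta\ge\sqrt{k/\Delta}$, we have
\[\log\log(k'/\Delta)\ge\log\log(k/\Delta)-1.\]
Applying (\ref{eq:small}) to the restricted circuit gives (\ref{eq:main}). Theorem~\ref{thm:main} is proved.

\section{Application: To Allow a Few Negations}

Theorem~\ref{thm:main} covers approximate thresholds, and this lets it tolerate NOT gates. We combine it with the lexicographic argument that goes back to Markov \cite{Markov58}.

\begin{thm}\label{thm:neg}
Let $2\Delta\le k\le(n+1)/2$. Suppose a $(k,\Delta)$-separator on $n$ inputs has $s$ gates, of which $\nu$ are NOT gates and the rest are AND and OR gates. Then
\begin{equation}
s\ge\frac n{576}\Bigl(\log\log\frac k\Delta-\nu-53\Bigr).
\end{equation}
In particular, circuits of size $O(n)$ for majority contain at least $\log\log n-O(1)$ NOT gates.
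\end{thm}

\begin{IEEEproof}
Assume the right-hand side is positive. Put $M=2^\nu$ and $Q=\lfloor(k/\Delta)^{1/M}\rfloor$. Then $Q\ge2$ and
\begin{equation}\label{eq:Q}
\log\log Q\ge\log\log(k/\Delta)-\nu-1.
\end{equation}

List the NOT gates in topological order. Let $\beta(A)\in\{0,1\}^\nu$ record the values entering them on input $A$. Suppose $A\subseteq A'$ and $\beta(A)\ne\beta(A')$, and let $u$ be the first index where they differ. Once the earlier NOT gates are frozen at their common values, the value entering gate $u$ is a monotone function. So it changes from $0$ to $1$. Thus $\beta$ is nondecreasing in the lexicographic order.

Put $r_j=\Delta Q^{M-j}$ for $0\le j\le M$, and choose $X_0$ of size $k-r_0$. Given $X_j$ with $j<M$, stop if $\beta$ is constant on the supersets of $X_j$ of size at most $k-r_{j+1}$. Otherwise there is a superset $X_{j+1}$ of size exactly $k-r_{j+1}$ with a larger value of $\beta$. The vector $\beta$ takes at most $M$ values, so we stop at some $j<M$. Write $\beta^*=\beta(X_j)$.

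Replace each NOT gate $u$ by the constant $1-\beta^*_u$. In the resulting monotone circuit, let $f_0$ be the output and let $f_u$ be the node that used to feed NOT gate $u$. Put
\begin{equation}
h=f_0\vee\bigvee_{u:\,\beta^*_u=0}f_u.
\end{equation}
We removed $\nu$ gates and added at most $\nu$, so $h$ has monotone size at most $s$. Consider any $A\supseteq X_j$.
\begin{itemize}
\item If $|A|\le k-r_{j+1}$, then $\beta(A)=\beta^*$ and the original circuit rejects $A$. So $h(A)=0$.
\item If $|A|\ge k$ and $\beta(A)=\beta^*$, then $f_0(A)=1$.
\item If $|A|\ge k$ and $\beta(A)\ne\beta^*$, the first differing index $u$ has $\beta^*_u=0$ and $f_u(A)=1$.
\end{itemize}
Fixing the inputs in $X_j$ to $1$ therefore makes $h$ a monotone $(r_j,r_{j+1})$-separator. It has $n'=n-|X_j|\ge n/2$ inputs. Moreover $r_j\le(n'+1)/2$ and $r_j/r_{j+1}=Q$. Theorem~\ref{thm:main} and (\ref{eq:Q}) give the claim.
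\end{IEEEproof}

\section{Further Implications}

\subsection{Which Thresholds Have Linear Size}

Exchanging AND with OR turns a circuit for $T^n_k$ into one for $T^n_{n-k+1}$. With $\kappa=\min(k,n-k+1)$, the monotone size of $T^n_k$ thus lies between $\Omega(n\log\log\kappa)$ and $O(n\log\kappa)$ for large $\kappa$. Consequently, a sequence of threshold functions has monotone circuits of linear size if and only if $\kappa$ stays bounded.

\subsection{Medians by Minima and Maxima}

A straight-line program of binary $\min$ and $\max$ operations becomes a monotone circuit on inputs from $\{0,1\}$. Computing the median of $n$ numbers in this way takes $\Omega(n\log\log n)$ operations, even if intermediate values can be reused freely. With branching, $O(n)$ comparisons suffice \cite{BFPRT73}.

\subsection{Slice Functions}

A $k$-slice function is $0$ on inputs with fewer than $k$ ones and $1$ on inputs with more than $k$ ones. Any circuit for it is a $(k+1,2)$-separator. So for large $k\le(n-1)/2$, \emph{every} $k$-slice function needs $\Omega(n\log\log k)$ monotone gates.

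Berkowitz \cite{Berkowitz82} showed that negations can be removed from circuits for slice functions at the price of a constant factor and an additive term. The additive term can be taken to be $O(n\log^2n)$ \cite{Valiant86}. Majority is a slice function of linear size with negations, so this term cannot be $O(n)$.

The additive term pays for the \emph{pseudo-complements} $T^{n-1}_{k}(x\text{ without }x_i)$, $i\in[n]$. By (\ref{eq:pseudo}), they yield $T^n_{k+1}$ with fewer than $2n$ further gates. Hence they too need $\Omega(n\log\log k)$ gates in the same range of $k$.

\section{Future Works}

This work does not determine the order of growth of $s(n)$. It lies between $n\log\log n$ and $n\log n$, and we expect the latter.

The proof loses an exponential at one identifiable place. The trace of a retained recruit has at most $\ell$ nodes, but (\ref{eq:hit}) protects its whole neighborhood, which may have about $2^\ell$ nodes. A round therefore raises the potential by only $n/2^{O(\ell)}$. If (\ref{eq:hit}) could be confined to the nodes next to the trace, with a loss polynomial in $\ell$, the same iteration would give $n(\log n)^{\Omega(1)}$. The difficulty is that the trace is correlated with the newly affordable nodes.

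\section{Conclusion}

Our argument for monotone circuits resembles the recyclable recruit-train-retain template from polar codes. Each round either hides enough inputs to fool the circuit or uses up a fixed share of its nodes. It follows that the price per input must grow with the resolution, and that majority has no monotone circuits of linear size.

\end{document}
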